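\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\hb}{\mathrm H_{\mathrm b}}
\newcommand{\T}{\operatorname{T}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Or}{\mathrm O}
\newcommand{\GG}{{\Gamma\backslash G}}
\newcommand{\Hh}{\mathcal H}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Maps that preserve the simplicial volume]{On maps of hyperbolic manifolds\\ that preserve the simplicial volume}
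\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study homomorphisms of the fundamental group of a finite volume hyperbolic $n$-manifold, $n\geq3$, that attain the Milnor--Wood bound for some bounded class of degree $n$. We prove that they are injective, whatever the target. We deduce that Dehn filling strictly decreases the simplicial volume in every dimension, as conjectured by Fujiwara and Manning. We also deduce that the Gromov--Thurston rigidity theorem for the mapping degree holds with no assumption on the target manifold.
\end{abstract}
\maketitle

\section{Introduction}

Given a complete oriented hyperbolic manifold $M$ of finite volume and dimension $n\geq3$, its simplicial volume is $\|M\|=\Vol(M)/v_n$, where $v_n$ is the volume of a regular ideal simplex \cite{Gr,Th}. Continuous maps do not increase the $\ell^1$-norm of a homology class, and a basic problem is to decide which maps defined on $M$ preserve the norm of its fundamental class.

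Thurston answered this in two cases. A map of degree $d$ between closed hyperbolic manifolds with $\|M\|=|d|\,\|N\|$ is homotopic to a Riemannian covering \cite[Theorem~6.4]{Th}, and hyperbolic Dehn filling in dimension three strictly decreases the volume \cite[Theorem~6.5.6]{Th}. Both results, like the volume rigidity theorems that followed them \cite{BCG,FK,BBI}, use the geometry of the target. In dimension $n\geq4$ a Dehn filling is not hyperbolic, and whether its simplicial volume must drop has remained open \cite{FM2,Ma}.

Here we show that a map which preserves the norm of the fundamental class is injective on the fundamental group, for an arbitrary target. The strategy comes from the work of Ben Simon, Burger, Hartnick, Iozzi and Wienhard on weakly maximal representations of surface groups \cite{BBHIW}. One regards the hypothesis as the case of equality between two dual norms, extracts from it information on a bounded cocycle, and shows that the cocycle cannot be blind to a normal subgroup.

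\subsection{Rigidity Theorems for the Simplicial Volume}
Let $\Gamma=\pi_1(M)$, and let $[M]$ be the fundamental class of a compact core $\overline M$ relative to its boundary. A homomorphism $\rho:\Gamma\to Q$ and a class $\kappa\in\hb^n(Q,\RR)$ define a number $\T_\kappa(\rho):=\langle\rho^*(\kappa),[M]\rangle$ (see \S~\ref{sec:transfer}), which satisfies the Milnor--Wood inequality
\begin{equation}\label{eq:mw}
|\T_\kappa(\rho)|\leq\|\kappa\|\,\|M\|\,.
\end{equation}

\begin{thm}[Gap Theorem]\label{thm:gap}
For every $\gamma\in\Gamma\smallsetminus\{e\}$ there is a constant $\vartheta=\vartheta(M,\gamma)<1$ such that
\[
|\T_\kappa(\rho)|\leq\vartheta\,\|\kappa\|\,\|M\|
\]
for every group $Q$, every homomorphism $\rho:\Gamma\to Q$ with $\rho(\gamma)=e$, and every $\kappa\in\hb^n(Q,\RR)$.
\end{thm}

In particular, if equality holds in \eqref{eq:mw} and $\T_\kappa(\rho)\neq0$, then $\rho$ is injective. The same is true for continuous bounded classes of topological groups, since forgetting the topology does not increase the norm.

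For the first application, assume that the boundary components $N_1,\dots,N_k$ of $\overline M$ are flat tori, with $k\geq1$, and choose in each $N_i$ a totally geodesic torus $T_i$ of positive dimension. The {\em filling} $M(T_1,\dots,T_k)$ is obtained from $\overline M$ by collapsing each parallel copy of each $T_i$ to a point \cite{FM1}. It is a closed oriented pseudomanifold, and it is the usual Dehn filling when the $T_i$ are circles. Fujiwara and Manning proved that its simplicial volume is at most $\Vol(M)/v_n$ if the $T_i$ have injectivity radius larger than $\pi$, and conjectured that this bound is never attained \cite[Conjecture~1.8]{FM2}.

\begin{thm}\label{thm:filling}
Every filling of $M$ satisfies
\[
\|M(T_1,\dots,T_k)\|<\frac{\Vol(M)}{v_n}\,.
\]
\end{thm}

\begin{rem}
No condition is imposed on the size of the $T_i$. The conjecture in \cite{FM2} has a second half, that the simplicial volumes of the fillings accumulate at $\Vol(M)/v_n$. We do not address that half here.
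\end{rem}

The second application removes the hypothesis on the target from Thurston's theorem.

\begin{thm}\label{thm:degree}
Assume that $M$ is closed. Let $N$ be any closed connected oriented $n$-manifold, and let $f:M\to N$ be a continuous map with $\|M\|=|\deg f|\,\|N\|$. Then there are a hyperbolic manifold $N_0$ and a homotopy equivalence $N\to N_0$ whose composition with $f$ is homotopic to a Riemannian covering.
\end{thm}

All three theorems follow from a statement about a single cocycle.

\begin{defi}
A $\Gamma$-invariant homogeneous cocycle $\beta:\Gamma^{n+1}\to[-1,1]$ is {\em extremal} if $\langle[\beta],[M]\rangle=\|M\|$. The {\em radical} $\Rad(\beta)$ is the set of $\gamma\in\Gamma$ such that
\[
\beta(\gamma\gamma_0,\gamma_1,\dots,\gamma_n)=\beta(\gamma_0,\gamma_1,\dots,\gamma_n)\quad\text{for all }\gamma_0,\dots,\gamma_n\in\Gamma\,.
\]
Since $\beta$ is invariant, this is a normal subgroup of $\Gamma$.
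\end{defi}

\begin{thm}\label{thm:radical}
The radical of an extremal cocycle is trivial.
\end{thm}

\subsection{Comparison with Earlier Results}
The non-strict form of Theorem~\ref{thm:filling} is proved in \cite{FM2} and, for all fillings, in \cite{BBFIPP}. The question of strictness in dimension four is also recorded in \cite{Ma}. Related statements for other invariants concern the volume of Einstein metrics on fillings \cite{An} and the spherical volume \cite{So}. Theorem~\ref{thm:degree} was known when $N$ is hyperbolic \cite{Th,BBI}, and in dimension three through geometrization (see \cite{De}). The theorem of Besson, Courtois and Gallot \cite{BCG} goes in the other direction: its target is locally symmetric, and it compares Riemannian volumes.

For surfaces, injectivity is \cite[Proposition~4.1]{BBHIW}. There, averaging over the isometry group shows that an extremal cocycle is maximal on almost every positive ideal triangle, so that it is the orientation cocycle. In higher dimension the same averaging determines the cocycle only on regular simplices. These form a null set, and moving one vertex by an element of the radical takes us out of it.

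We therefore study how an extremal cocycle departs from its maximum near a regular simplex. This {\em defect} is non-negative and, on average, exactly of second order (\S~\ref{sec:defect}). The main new step is that the rescaled defect has a mean value property (\S~\ref{sec:mean}), which yields some regularity although the cocycle is only measurable. A non-trivial radical makes the defect vanish on a dense set, hence everywhere, and this is impossible (\S~\ref{sec:radical}). Throughout we use the observation, familiar from smearing \cite{Th} and from \cite{BBI}, that an average twisted by the orientation kills any configuration fixed by a reflection.

\section{The Transfer Formula}\label{sec:transfer}
In this section we fix the notation, recall how the evaluation on $[M]$ is computed by an integral, and estimate the volume near a regular simplex.

\medskip
Cohomology has real coefficients. The maps
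\[
\hb^n(\Gamma)\longrightarrow\hb^n(\overline M)\longleftarrow\hb^n(\overline M,\partial\overline M)
\]
are isometric isomorphisms, the second because the boundary components have amenable fundamental groups \cite{Gr,BBFIPP}. This defines $\langle\,\cdot\,,[M]\rangle$ on $\hb^n(\Gamma)$ and gives \eqref{eq:mw}.

Put $m=n-1$. We use the upper half space $\HH^n=\RR^m\times(0,\infty)$, with boundary $S=\RR^m\cup\{\infty\}$ and base point $o=(0,1)$. Let $G$ be the full isometry group, $\eps:G\to\{\pm1\}$ the orientation character, and $K$ the stabilizer of $o$. We write $M=\Gamma\backslash\HH^n$ and normalize the Haar measure of $G$, which is bi-invariant, so that $\GG$ has mass one. Besides the linear group $\Or(m)<K$, we use the elements of $G$ given by
\[
t_w(x)=x+w\,,\qquad a_s(x)=sx\,,\qquad\bar t_b(x)=(x^*+b)^*\,,
\]
where $w,b\in\RR^m$, $s>0$ and $x^*=x/|x|^2$. Note that $\bar t_b(x)=x+O(|x|^2)$ near $0$. The visual probability measure of $p\in\HH^n$ is $\lambda_p$, and $\lambda:=\lambda_o$. Distances on $S$ are taken in the round metric. The letters $C$ and $c$ denote positive constants.

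Let $v(\sigma)$ be the signed volume of the simplex spanned by $\sigma\in(\overline{\HH^n})^{n+1}$, divided by $v_n$. The function $v$ is continuous at non-degenerate simplices \cite[\S~11.4]{Ra}. It satisfies $|v|\leq1$, with equality at the regular ideal simplices \cite{HM}.

We regard a function on $\Gamma^{n+1}$ as a function on $(\HH^n)^{n+1}$ by means of a fixed equivariant Borel map $\HH^n\to\Gamma$.

\begin{prop}[{\cite[\S\S~2 and 3.2]{BBI}}]\label{prop:transfer}
Let $\beta:\Gamma^{n+1}\to\RR$ be a bounded invariant cocycle. Then, for almost every $\sigma\in(\HH^n)^{n+1}$,
\[
\int_\GG\eps(g)\,\beta(g\sigma)\,dg=\frac{\langle[\beta],[M]\rangle}{\|M\|}\,v(\sigma)\,.
\]
\end{prop}

Indeed, the commutativity of the transfer maps proved in \cite[\S~3.2]{BBI} says that the two sides define the same class in the bounded cohomology of $G$ twisted by $\eps$, and by \cite[\S~2]{BBI} there are no non-zero coboundaries in degree $n$.

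Let $F_0$ be the ordered set of vertices of a regular Euclidean $m$-simplex inscribed in the unit sphere of $\RR^m$, ordered so that $v(\infty,F_0)=1$. Then $v(0,F_0)=-1$.

\begin{lemma}\label{lem:volume}
\begin{enumerate}
\item If each vertex of $F$ is within $\delta$ of the corresponding vertex of $F_0$, and $\delta^{-1}\leq|x|\leq\infty$, then $1-v(x,F)\leq C\delta^2$.
\item For $|x|$ large, $1-v(x,F_0)\geq c|x|^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $F=(x_0,\dots,x_m)$ span a simplex of Euclidean volume $|F|$. Integrating along vertical lines gives
\[
v_n\,|v(\infty,F)|=\frac{|F|}{m}\int\Big(\sum_{i<j}\tau_i\tau_j|x_i-x_j|^2\Big)^{-m/2}d\tau\,,
\]
where $d\tau$ is the uniform probability measure on barycentric coordinates. The integral converges because $m\geq2$, and one can differentiate under it. Since $x$ can be moved to $\infty$ by $\bar t_{-x^*}$, the function $v$ is smooth near $(\infty,F_0)$. It has a maximum there, and (1) follows.

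(2) Let $\Pi$ be the hyperplane spanned by $F_0$, let $\Delta\subset\Pi$ be the convex hull of $F_0$, and let $\pi(x)$ be the orthogonal projection of $x$ to $\Pi$. For $|x|>1$ the same integration, after moving $x$ to $\infty$, reads
\[
v_n\,v(x,F_0)=\frac1m\int_\Delta\sech d(p,\pi(x))\,dp\,.
\]
On $\Pi\cong\HH^m$ the Laplacian of $\sech d(p,\cdot)$ is $(2-m)\sech d-2\sech^3d$, which is negative. Thus the right hand side is a strictly superharmonic function of $\pi(x)$. By the symmetries of $F_0$, its Hessian at $\pi(\infty)=o$ is a multiple of the metric, so it is negative definite. Finally, $\pi$ is a local diffeomorphism at $\infty$.
\end{proof}

\section{The Defect of an Extremal Cocycle}\label{sec:defect}
In this section and the next two, $\beta$ is an extremal cocycle and $\Lambda:=\Rad(\beta)$. We move $\beta$ to the boundary and introduce the function that measures its distance from the maximum.

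\subsection{Boundary Values}
The passage to the boundary is the usual one by amenability \cite{BM}. We carry it out by hand because we need to evaluate on null sets of simplices.

For $\xi\in S$ let $r_\xi$ be the ray from $o$ to $\xi$. Let $\mu_{j,\xi}$ be the average, over $t\in[j,2j]$, of the normalized volume measure of the unit ball around $r_\xi(t)$. As $j\to\infty$, these measures converge weakly to the Dirac mass at $\xi$. Rays with the same endpoint are asymptotic up to a shift of the parameter, so for all $g\in G$ and $\xi\in S$
\begin{equation}\label{eq:reiter}
\|g_*\mu_{j,\xi}-\mu_{j,g\xi}\|\longrightarrow0
\end{equation}
in total variation. The functions
\[
\alpha_j(\xi_0,\dots,\xi_n):=\int\beta\,d(\mu_{j,\xi_0}\otimes\dots\otimes\mu_{j,\xi_n})
\]
are Borel cocycles $S^{n+1}\to[-1,1]$.

Fix a non-principal ultrafilter on the integers $j\geq1$. A {\em family of simplices} is a measurable map $\sigma:X\to S^{n+1}$ defined on a $\sigma$-finite measure space. We define $\alpha(\sigma)\in L^\infty(X)$ to be the weak-$*$ limit of $\alpha_j\circ\sigma$ along the ultrafilter. This definition commutes with changes of variables that preserve the measure class, including projections that forget a variable. By dominated convergence, a linear identity that the $\alpha_j$ satisfy pointwise in the limit holds almost everywhere for $\alpha$. Hence, along every family and almost everywhere:
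\begin{itemize}
\item $|\alpha|\leq1$, and $\alpha$ satisfies the cocycle identity;
\item by \eqref{eq:reiter}, $\alpha$ is invariant under the diagonal action of $\Gamma$, and under the action of $\Lambda$ on the first vertex.
\end{itemize}

Let $F$ be the ordered set of vertices of an $m$-simplex in $\RR^m$. Using families indexed by $G\times S$ and by $G$, we set
\[
h_F(g,x):=1-\eps(g)\,\alpha(gx,gF)\,,\qquad h_F^\infty(g):=1-\eps(g)\,\alpha(g\infty,gF)\,.
\]
These functions take values in $[0,2]$ and are defined on $\GG$ in the variable $g$.

\begin{lemma}\label{lem:average}
For almost every $x\in S$,
\[
\int_\GG h_F(g,x)\,dg=1-v(x,F)\,,\qquad\int_\GG h^\infty_F(g)\,dg=1-v(\infty,F)\,.
\]
\end{lemma}
\begin{proof}
Let $\sigma=(\xi_0,\dots,\xi_n)$ be a non-degenerate ideal simplex, let $\mu_{j,\sigma}$ be the product of the $\mu_{j,\xi_i}$, and let $\mathcal D\subset G$ be a Borel fundamental domain for $\Gamma$. By \eqref{eq:reiter} and Proposition~\ref{prop:transfer},
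\[
\int_{\mathcal D}\eps(g)\,\alpha_j(g\sigma)\,dg=\int v\,d\mu_{j,\sigma}+o(1)\longrightarrow v(\sigma)\,.
\]
Taking $\sigma=(\infty,F)$ gives the second formula. Taking $\sigma=(x,F)$ and integrating against a test function of $x$ gives the first.
\end{proof}

\subsection{The Defect}
\begin{defi}
The {\em defect} of $\beta$ is the function $u\in L^\infty(S\times G)$ given by $u(y,g):=1-\eps(g)\,\alpha(y,gF_0)$. Its {\em rescalings} are
\[
u_s(y,g):=s^{-2}u(y,ga_s)\,,\qquad0<s\leq1\,.
\]
\end{defi}

Thus $u_s(y,g)$ concerns a small regular face near $g0$, which forms a regular simplex with the vertex $g\infty$, and a competing vertex $y$. We have $u_s\geq0$ and
\begin{equation}\label{eq:invariance}
u_s(\gamma y,\gamma g)=u_s(y,g)\ \ (\gamma\in\Gamma)\,,\qquad u_s(\gamma y,g)=u_s(y,g)\ \ (\gamma\in\Lambda)\,.
\end{equation}
By Lemma~\ref{lem:average}, the integral of $u_s(gx,g)$ over $\GG$ is $s^{-2}(1-v(x/s,F_0))$. Lemma~\ref{lem:volume} therefore gives, for almost every $x$,
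\begin{align}
\int_\GG u_s(gx,g)\,dg&\leq C|x|^{-2}\,,\label{eq:upper}\\
\int_\GG u_s(gx,g)\,dg&\geq c|x|^{-2}\quad\text{if }|x|\geq Cs\,.\label{eq:lower}
\end{align}

\begin{lemma}\label{lem:sphere}
Let $E\subset G$ be compact and right $K$-invariant. Then the function $y\mapsto\int_Eu_s(y,g)\,dg$ is essentially constant on $S$.
\end{lemma}
\begin{proof}
Let $F=sF_0$, with faces $\partial_iF$. By the cocycle identity,
\[
u(y',ga_s)-u(y,ga_s)=\sum_{i=0}^m(-1)^i\eps(g)\,\alpha(y,y',g\,\partial_iF)\,.
\]
The $n-1$ vertices of $\partial_iF$ lie, together with $o$, in the closure of a hyperplane. So they are fixed by a reflection $r\in K$. The substitution $g\mapsto gr$ preserves $E$ and changes the sign of the $i$-th term, whose integral over $E$ therefore vanishes.
\end{proof}

\section{A Mean Value Property}\label{sec:mean}
In this section we compare $u_s(y,g)$ with $u_s(y,g\bar t_b)$. Passing from $g$ to $g\bar t_b$ keeps the position and size of the small face to first order, and moves the vertex $g\infty$. We show that, after averaging over the rotations of the face, the change in the defect is non-negative and independent of $y$, up to a small error.

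\begin{defi}\label{defi:admissible}
Let $c_0>0$. A Borel function $f$ on $\GG\times\RR^m$ is {\em $c_0$-admissible} if:
\begin{enumerate}
\item $f(gR,R^{-1}x)=f(g,x)$ for all $R\in\Or(m)$;
\item the translates $f_w(g,x):=f(gt_w,x-w)$ are of class $C^3$ in $w$ for $|w|<c_0$, and their derivatives in $w$ of orders $0,\dots,3$ are bounded by
\[
\omega(x):=c_0^{-1}(1+|x|)^{-2m}\,\mathbf 1_{\{|x|\geq c_0\}}\,.
\]
\end{enumerate}
\end{defi}

\begin{prop}\label{prop:mean}
Let $f$ be $c_0$-admissible. For $|b|\leq1$ and $s$ small,
\begin{multline*}
\iint f(g,x)\big(u_s(gx,g\bar t_b)-u_s(gx,g)\big)\,dx\,dg\\
=\int_\GG\Big(\int f(g,x)\,dx\Big)\,e_{s,b}(g)\,dg+O(s)\,,
\end{multline*}
where $e_{s,b}\geq0$ is a bounded function that does not depend on $f$. The range of $s$ and the implied constant depend only on $c_0$ and $n$.
\end{prop}

\begin{proof}
There is a constant $C_1$ such that, for $|b|\leq1$ and $s$ small, each vertex of $\bar t_b(sF_0)$ is within $C_1s^2$ of the corresponding vertex of $sF_0$. We call $F=(x_0,\dots,x_m)$ {\em near} if it has this property. For such $F$, Lemmas~\ref{lem:volume} and \ref{lem:average} give
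\begin{equation}\label{eq:small}
\iint\omega(x)\big(h_F(g,x)+h_F^\infty(g)\big)\,dx\,dg=O(s^2)\,.
\end{equation}
Set
\[
I(F,w):=\iint f_w\,(h_F-h_F^\infty)\,dx\,dg\,.
\]
By \eqref{eq:small}, if $F$ is near and $w=O(s)$, then
\begin{equation}\label{eq:move}
I(F,w)=O(s^2)\quad\text{and}\quad I(F,w)=I(F,0)+O(s^3)\,.
\end{equation}
We claim that $I(F,0)$ is the same for all near $F$, up to $O(s^3)$.

For an $m$-tuple $\tau$ in $\RR^m$ put $\theta_\tau(g,x):=\eps(g)\,\alpha(g\infty,gx,g\tau)$. Then $|\theta_\tau|\leq1$, and the cocycle identity reads
\begin{equation}\label{eq:cocycle}
h_F-h_F^\infty=\sum_{i=0}^m(-1)^i\theta_{\partial_iF}\,.
\end{equation}
Let $r\in G$ be the Euclidean reflection of $\RR^m$ in a hyperplane containing $\tau$. The substitution $(g,x)\mapsto(gr,r^{-1}x)$ preserves $dx\,dg$ and changes $\theta_\tau$ into $-\theta_\tau$. Since $rt_w\in t_{r(w)}\Or(m)$, Definition~\ref{defi:admissible}(1) shows that it changes $f_w$ into $f_{r(w)}$. Hence
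\begin{equation}\label{eq:reflect}
\iint f_w\,\theta_\tau=\frac12\iint(f_w-f_{r(w)})\,\theta_\tau\,,
\end{equation}
and this vanishes if $w$ is a vertex of $\tau$. The vertex $x_j$ belongs to every face of $F$ except $\tau:=\partial_jF$. So \eqref{eq:cocycle} and \eqref{eq:reflect} give the exact formula
\begin{equation}\label{eq:oneface}
I(F,x_j)=\frac{(-1)^j}2\iint(f_{x_j}-f_{r(x_j)})\,\theta_\tau\,.
\end{equation}

Now let $F$ and $F'$ be near, and assume that they differ only in the $j$-th vertex. They have the same face $\tau$. Write $x_j=p+\ell\nu$ and $x'_j=p'+\ell'\nu$, where $p,p'$ lie in the hyperplane of $\tau$ and $\nu$ is a unit normal. Then $\ell$ is comparable to $s$, $\ell'/\ell=1+O(s)$ and $|p-p'|=O(s^2)$. Taylor's formula yields
\begin{align*}
f_{x_j}-f_{r(x_j)}&=2\ell\,\partial_\nu f_p+O(s^3\omega)\,,\\
f_{x'_j}-f_{r(x'_j)}&=2\ell'\,\partial_\nu f_{p'}+O(s^3\omega)=2\ell'\,\partial_\nu f_p+O(s^3\omega)\,.
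\end{align*}
Since $\omega$ is integrable and $|\theta_\tau|\leq1$, it follows from \eqref{eq:oneface} that
\[
I(F',x_j')=\frac{\ell'}{\ell}\,I(F,x_j)+O(s^3)\,.
\]
By \eqref{eq:move}, $I(F',0)=I(F,0)+O(s^3)$. Changing one vertex at a time proves the claim.

We apply the claim to $sF_0$ and to $F=\bar t_b(sF_0)$. We have
\[
h_{sF_0}(g,x)=s^2u_s(gx,g)\,,\qquad h_F(g,x)=s^2u_s(gx,g\bar t_b)\,.
\]
Moreover $h^\infty_{sF_0}=0$, because this function is non-negative and has integral zero by Lemma~\ref{lem:average}. Dividing by $s^2$ gives the assertion with $e_{s,b}=s^{-2}h_F^\infty$.
\end{proof}

\section{On the Radical of an Extremal Cocycle}\label{sec:radical}
In this section we prove Theorem~\ref{thm:radical}. We assume that $\Lambda\neq\{e\}$ and derive a contradiction. The limit set of the infinite normal subgroup $\Lambda$ is non-empty and $\Gamma$-invariant, so it is all of $S$. Consequently every $\Lambda$-orbit in $S$ is dense.

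\subsection{Dimension Three}
For $n=3$ it suffices to compare two rates of decay. Consider the Poisson transform
\[
\hat u(p,g):=\int_Su(y,g)\,d\lambda_p(y)\,,
\]
and let $o_t=(0,e^t)$. By Lemmas~\ref{lem:volume} and \ref{lem:average}, for $t\geq1$,
\begin{equation}\label{eq:decay}
\int_\GG\hat u(go_t,g)\,dg\leq C\int_{\RR^2}\min(1,|x|^{-2})\frac{e^{2t}\,dx}{(e^{2t}+|x|^2)^2}\leq Cte^{-2t}\,.
\end{equation}

Let $D_t(g)$ be the distance between the images of $go$ and $go_t$ in $\Lambda\backslash\HH^3$. Since $\Lambda$ is normal, this is a continuous function on $\GG$. The function $\hat u(\cdot,g)$ is $\Lambda$-invariant, and $\lambda_{p'}\geq e^{-2d(p,p')}\lambda_p$. Therefore
\begin{equation}\label{eq:harnack}
\hat u(go_t,g)\geq e^{-2D_t(g)}\,\hat u(go,g)\,.
\end{equation}
The last factor is positive for almost every $g$. Indeed, by Lemma~\ref{lem:average}, the integral of $2-u(gx,g)\geq0$ over $\GG$ is $1+v(x,F_0)$, which tends to $0$ as $x\to0$.

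Take $\gamma\in\Lambda\smallsetminus\{e\}$ and $T=d(o,\gamma o)$. The function $D_T$ is at most $T$ and vanishes somewhere, so its integral is at most $(1-2\eta)T$ for some $\eta\in(0,1/2)$. We have $D_{t+t'}(g)\leq D_t(g)+D_{t'}(ga_{e^t})$. Hence $\int D_t\leq(1-2\eta)t$ whenever $t$ is a multiple of $T$, and then $D_t\leq(1-\eta)t$ on a set of measure at least $\eta$. Choose $c>0$ such that $\hat u(go,g)\geq c$ outside a set of measure $\eta/2$. By \eqref{eq:harnack}, the left hand side of \eqref{eq:decay} is at least $\frac12c\eta\,e^{-2(1-\eta)t}$. This is a contradiction for $t$ large.

\subsection{Vanishing on Compact Sets}
From now on $n\geq4$, so that $|x|^{-2}$ is $\lambda$-integrable. By \eqref{eq:upper}, the functions
\[
U_s(g):=\int_Su_s(gx,g)\,d\lambda(x)
\]
are bounded in $L^1(\GG)$, uniformly in $s$.

\begin{prop}\label{prop:vanish}
For every compact $E\subset G$, we have $\int_EU_s\,dg\to0$ as $s\to0$.
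\end{prop}

\begin{proof}
Consider the measures $\Hh_s:=u_s(y,g)\,d\lambda(y)\,dg$ on $S\times G$. A compact set $E$ meets each $\Gamma$-orbit in a bounded number of points, and $g_*\lambda$ is comparable to $\lambda$ for $g\in E$. So \eqref{eq:upper} gives, for every Borel set $B\subset S$,
\begin{equation}\label{eq:local}
\Hh_s\{(gx,g):\,g\in E,\ x\in B\}\leq C_E\int_B|x|^{-2}\,d\lambda(x)\,.
\end{equation}
In particular the $\Hh_s$ are locally uniformly bounded. It suffices to show that any weak limit $\Hh$, along a sequence $s\to0$, is zero. We use three properties of $\Hh$.

\medskip\noindent
(a) {\em The set $\{y=g0\}$ is $\Hh$-null.} This follows from \eqref{eq:local} with $B$ a small ball around $0$.

\medskip\noindent
(b) {\em For $\gamma\in\Lambda$ and $E$ compact,}
\[
\Hh\{(y,g):\,g\in E,\ d(\gamma y,g\infty)<\delta\}\leq C_{E,\gamma}\,\delta^{m+2}\,.
\]
For $\gamma=e$ this is \eqref{eq:local} with $B$ a ball of radius $C\delta$ around $\infty$. The general case follows from the second identity in \eqref{eq:invariance}, applied to $\Hh_s$, since $\gamma$ has bounded Jacobian on $S$.

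\medskip\noindent
(c) {\em Let $\psi\in C(S)$ satisfy $\int\psi\,d\lambda=0$. Let $\varphi\in C_c^\infty(G)$ be right $\Or(m)$-invariant, with $g0\notin\supp\psi$ for all $g\in\supp\varphi$. Then, for $|b|\leq1$,}
\begin{equation}\label{eq:harmonic}
\Hh(\psi\otimes\varphi)=\Hh\big(\psi\otimes\varphi(\,\cdot\,\bar t_b^{-1})\big)\,.
\end{equation}
To see this, write $g^*\lambda=J(g,x)\,dx$ and set
\[
f(g,x):=\sum_{\gamma\in\Gamma}\varphi(\gamma g)\,\psi(\gamma gx)\,J(\gamma g,x)\,.
\]
The sum has a bounded number of non-zero terms. In $f_w$ only the factor $\varphi(\gamma gt_w)$ depends on $w$, and $J(g,x)\leq C(1+|x|)^{-2m}$ for $g$ in a compact set. The condition on the supports makes $f_w$ vanish for $x$ and $w$ close to $0$. So $f$ is admissible, and $\int f(g,x)\,dx=0$ for every $g$. After unfolding the sum, Proposition~\ref{prop:mean} says that \eqref{eq:harmonic} holds for $\Hh_s$ up to $O(s)$.

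\medskip
Now let $\chi\in C_c^\infty(G)$ be non-negative and right $\Or(m)$-invariant. Let $\psi_0$ be a continuous probability density on $(S,\lambda)$ whose support does not contain $g0$ for any $g\in\supp\chi$, and put $V=\{\psi_0>0\}$. Let $\mu$ be the image of $\chi\Hh|_{V\times G}$ under $(y,g)\mapsto(y,g\infty)$. This is a finite measure on $V\times S$. In view of (a), it is enough to prove that $\mu=0$ for all such choices.

Let $\Psi$ be the projection of $\psi_0\mu$ to the second factor, and set
\[
L:=\mu-\lambda|_V\otimes\Psi\,.
\]
Let $\psi\in C(S)$ vanish outside $V$, and let $\eta\in C^\infty(S)$. Then
\[
L(\psi\otimes\eta)=\Hh(\tilde\psi\otimes\varphi)\,,\quad\text{where }\tilde\psi=\psi-\lambda(\psi)\psi_0\text{ and }\varphi(g)=\chi(g)\eta(g\infty)\,,
\]
and (c) applies to $\tilde\psi$ and $\varphi$. We average \eqref{eq:harmonic} against a smooth probability density $\zeta(b)$ with compact support in the unit ball. The map $b\mapsto g\bar t_b^{-1}\infty$ is a diffeomorphism from $\RR^m$ onto $S\smallsetminus\{g0\}$. Hence there is $P\in C_c^\infty(G\times S)$, independent of $\eta$, such that
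\[
\int\varphi(g\bar t_b^{-1})\zeta(b)\,db=\int_SP(g,z)\eta(z)\,d\lambda(z)\,.
\]
We obtain
\begin{equation}\label{eq:disintegration}
L(\psi\otimes\eta)=\int_SL_z(\psi)\,\eta(z)\,d\lambda(z)\,,\qquad L_z(\psi):=\Hh\big(\tilde\psi\otimes P(\cdot,z)\big)\,.
\end{equation}
Each $L_z$ is a finite signed measure on $V$ with $L_z(\psi_0)=0$. Since $P$ is Lipschitz and has compact support, there is a finite positive measure $\nu$ on $V$ such that
\begin{equation}\label{eq:lipschitz}
|L_z-L_{z'}|\leq d(z,z')\,\nu\quad\text{for all }z,z'\in S\,.
\end{equation}

We claim that $L_{z_0}\leq0$ for every $z_0\in S$. Let $\epsilon>0$ and $y_0\in V$. As $\Lambda y_0$ is dense, there are $\gamma\in\Lambda$ and a neighborhood $V'\subset V$ of $y_0$ such that $\gamma V'$ lies in the ball of radius $\epsilon$ around $z_0$. For $\psi\in C_c(V')$ non-negative, put
\[
\Theta_\delta(y,z):=\psi(y)\,\mathbf 1_{\{d(\gamma y,z)<\delta\}}\big/\lambda(B_\delta)\,,
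\]
where $B_\delta\subset S$ is a ball of radius $\delta$. By \eqref{eq:disintegration}, \eqref{eq:lipschitz} and (b),
\[
L_{z_0}(\psi)-(\epsilon+\delta)\nu(\psi)\leq L(\Theta_\delta)\leq\mu(\Theta_\delta)\leq C\delta^2\,,
\]
with $C$ independent of $\delta$. Letting $\delta\to0$, we see that $L_{z_0}\leq\epsilon\nu$ near every point of $V$, hence on $V$. As $\epsilon$ is arbitrary, the claim follows.

Since $L_{z_0}(\psi_0)=0$ and $\psi_0>0$ on $V$, we get $L_{z_0}=0$ for all $z_0$. That is, $\mu=\lambda|_V\otimes\Psi$. Property (b) now reads
\[
\int_S\lambda\{y\in V:\,d(\gamma y,z)<\delta\}\,d\Psi(z)=O(\delta^{m+2})\,.
\]
Dividing by $\delta^m$ and using Fatou's lemma, we find $\Psi(\gamma V)=0$ for every $\gamma\in\Lambda$. The sets $\gamma V$ cover $S$, so $\Psi=0$ and $\mu=0$.
\end{proof}

If $M$ is closed, Proposition~\ref{prop:vanish} contradicts \eqref{eq:lower}, and Theorem~\ref{thm:radical} is proved. In general we still have to show that the mass in \eqref{eq:lower} does not escape into the cusps.

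\subsection{The Cusps}
Choose a $\Gamma$-invariant family of disjoint horoballs covering the cusps. Let $\hgt(g)$ be the depth of $go$ in these horoballs, with $\hgt(g)=0$ outside them. The sublevel sets of $\hgt$ in $\GG$ are compact. If $go$ lies in the horoball centered at $p\in S$, we put $q(g):=g^{-1}p$. Both $\hgt$ and $q$ are left $\Gamma$-invariant. The condition $|q(g)|\leq10$ ensures that the ray from $go$ to $g\infty$ heads out of the horoball without delay.

\begin{lemma}\label{lem:cusp}
For all $T\geq1$ and $0<s\leq1$, the integral of $U_s$ over the subset $\{\hgt\geq T,\ |q|\leq10\}$ of $\GG$ is at most $Ce^{-2T}$.
\end{lemma}
\begin{proof}
By summing a geometric series, it is enough to treat the set $A_T$ on which $T\leq\hgt\leq T+1$ and $|q|\leq10$. We may also treat one cusp at a time. Fix a center $p$ representing that cusp, and let $p_T$ be the point at distance $T$ from $o$ on the ray to $p$.

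Let $g$ represent a point of $A_T$, with $go$ in the horoball centered at $p$, and put $g'=ga_{e^T}$. In the coordinates given by $g^{-1}$, the center of the horoball is $q=q(g)$, the point $g'o$ is $(0,e^T)$, and the signed depth of $(0,t)$ is
\[
\hgt(g)+\log\frac{t(1+|q|^2)}{t^2+|q|^2}\,.
\]
Since $|q|\leq10$, the point $g'o$ is at bounded distance from the bounding horosphere. Also, $go$ is at bounded distance from the point reached at time $T$ on the ray from $g'o$ to $p$. The stabilizer of $p$ in $\Gamma$ is cocompact on the horosphere. So we can choose the representative $g$ in such a way that $g'$ lies in a fixed compact right $K$-invariant set $E$. Then $d(go,p_T)$ is bounded, and hence $g_*\lambda=\lambda_{go}\leq C\lambda_{p_T}$.

Put $s'=se^{-T}$, so that $u_s(y,g)=e^{-2T}u_{s'}(y,g')$. We obtain
\[
\int_{A_T}U_s\,dg\leq Ce^{-2T}\int_S\int_Eu_{s'}(y,g')\,dg'\,d\lambda_{p_T}(y)\,.
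\]
By Lemma~\ref{lem:sphere} we may replace $\lambda_{p_T}$ by $\lambda$. The double integral is then $\Hh_{s'}(S\times E)$, which is bounded by \eqref{eq:local}.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:radical}]
Let $\psi\geq0$ be a non-zero smooth radial function supported in $\{1\leq|x|\leq2\}$, and set
\[
W_s(g):=\int\psi(x)\,u_s(gx,g)\,dx\leq CU_s(g)\,.
\]
By \eqref{eq:lower}, $\int_\GG W_s\geq c>0$ for all small $s$. We fix $T$ large and split $\GG$ into three parts.

On $\{\hgt\leq T+1\}$ the integral of $W_s$ tends to $0$ with $s$, by Proposition~\ref{prop:vanish}. On $\{\hgt\geq T+1,\ |q|\leq10\}$ it is at most $Ce^{-2T}$, by Lemma~\ref{lem:cusp}.

For the remaining part, let $\chi:(-\infty,\infty]\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty]$. The function
\[
\varphi(g):=\chi(\hgt(g)-T)\,\chi(|q(g)|-9)\,,
\]
extended by $0$ outside the horoballs, is right $\Or(m)$-invariant and equals $1$ on $\{\hgt\geq T+1,\ |q|\geq10\}$. Inside a horoball,
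\[
q(gt_w)=q(g)-w\,,\qquad\hgt(gt_w)=\hgt(g)+\log\frac{1+|q(g)|^2}{1+|q(g)-w|^2}\,,
\]
where the logarithm is $0$ if $q(g)=\infty$. Hence $f(g,x)=\varphi(g)\psi(x)$ is $c_0$-admissible, with $c_0$ independent of $T$. Fix $b$ with $|b|=1$. Since $f\geq0$, Proposition~\ref{prop:mean} gives
\[
\int\varphi W_s\,dg\leq\iint\varphi(g)\psi(x)\,u_s(gx,g\bar t_b)\,dx\,dg+Cs\leq C\int\varphi(g)\,U_s(g\bar t_b)\,dg+Cs\,.
\]
If $\varphi(g)\neq0$, then $|q(g)|>9$, so that $q(g\bar t_b)=(q(g)^*-b)^*$ has norm at most $9/8$. Moreover $\hgt(g\bar t_b)\geq T-d(o,\bar t_bo)$. By Lemma~\ref{lem:cusp}, the right hand side is at most $Ce^{-2T}+Cs$.

Adding the three contributions and letting $s\to0$, we find $c\leq Ce^{-2T}$. This is false for $T$ large.
\end{proof}

\section{Structure of Norm Preserving Maps}\label{sec:structure}
In this section we deduce the remaining theorems of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
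Let $\mathcal Z_\gamma$ be the set of invariant cocycles $\beta:\Gamma^{n+1}\to[-1,1]$ with $\gamma\in\Rad(\beta)$. It is compact and metrizable for pointwise convergence, and it is stable under $\beta\mapsto-\beta$. By Proposition~\ref{prop:transfer} and dominated convergence, the function $\beta\mapsto\langle[\beta],[M]\rangle/\|M\|$ is continuous on $\mathcal Z_\gamma$. Its maximum $\vartheta$ is at most $1$, and Theorem~\ref{thm:radical} excludes $\vartheta=1$.

Let $\rho(\gamma)=e$ and $\|\kappa\|<1$. Then $\kappa$ is represented by a cocycle with values in $[-1,1]$, whose pullback lies in $\mathcal Z_\gamma$. Thus $|\T_\kappa(\rho)|\leq\vartheta\|M\|$, and the theorem follows by scaling $\kappa$.
\end{proof}

\begin{cor}\label{cor:maps}
Let $(X,Y)$ be a pair of countable CW-complexes, with $X$ connected, and let $f:(\overline M,\partial\overline M)\to(X,Y)$ be continuous. If $f_*:\Gamma\to\pi_1(X)$ is not injective, then $\|f_*[M]\|_1<\|M\|$.
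\end{cor}
\begin{proof}
By duality, $\|f_*[M]\|_1$ is the supremum of $\langle f^*(\xi),[M]\rangle$ over the classes $\xi\in\hb^n(X,Y)$ of norm at most one. The canonical isomorphism $\hb^n(\pi_1(X))\cong\hb^n(X)$ is natural and isometric \cite{Gr,Iv}. So the image of $\xi$ in $\hb^n(X)$ corresponds to a class $\kappa$ of $\pi_1(X)$ with $\|\kappa\|\leq1$, and $\langle f^*(\xi),[M]\rangle=\T_\kappa(f_*)$. Now apply Theorem~\ref{thm:gap} to a non-trivial element of the kernel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:filling}]
Let $X$ be the filling and let $Y$ be the image of $\partial\overline M$ in $X$. The components of $Y$ are tori or points, so $\hb^n(X,Y)\to\hb^n(X)$ is an isometric isomorphism \cite{BBFIPP}. By duality, $[X]$ has the same norm as its image in $\mathrm H_n(X,Y)$. That image is $f_*[M]$, where $f:\overline M\to X$ is the quotient map. The non-trivial subgroup $\pi_1(T_1)<\Gamma$ lies in the kernel of $f_*$, so Corollary~\ref{cor:maps} applies.
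\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
We have $\|f_*[M]\|_1=\|M\|>0$. Hence $\deg f\neq0$ and, by Corollary~\ref{cor:maps}, $f_*$ is injective. Its image has finite index in $\pi_1(N)$. Let $N'\to N$ be the corresponding finite covering, and let $f':M\to N'$ be a lift of $f$, which is an isomorphism on fundamental groups.

Since $M$ is aspherical, $f'$ has a left homotopy inverse, so $\deg f'=\pm1$. By Poincar\'e duality with coefficients in $\mathbb Z\Gamma$, the map $f'$ is surjective on the homology of the universal coverings \cite[Lemma~2.2]{Wa}. Thus $N'$ is aspherical. So is $N$, and $\pi_1(N)$ is torsion free.

Identify $\Gamma$ with its image in $\pi_1(N)$, and let $\Gamma_0<\Gamma$ be a finite index subgroup that is normal in $\pi_1(N)$. By Mostow rigidity, conjugation of $\Gamma_0$ by an element of $\pi_1(N)$ is induced by a unique isometry of $\HH^n$. This defines a homomorphism $\pi_1(N)\to G$ extending the inclusion of $\Gamma$. Its kernel is finite, hence trivial, and its image is a torsion free lattice containing $\Gamma$. Let $N_0$ be the quotient of $\HH^n$ by this lattice. Since $N$ and $N_0$ are aspherical, the isomorphism of their fundamental groups is induced by a homotopy equivalence. Its composition with $f$ induces the same homomorphism as the covering $M\to N_0$, so the two maps are homotopic.
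\end{proof}

\section{Examples}
We end with two illustrations of the strict inequality, and an example showing that the hypothesis on the source is needed.

\subsection{Fillings in Dimension Four}
Let $X$ be obtained by filling all cusps of a hyperbolic $4$-manifold $M$ along circles. Then $\chi(X)=\chi(M)$ and $\Vol(M)=\frac{4\pi^2}3\chi(M)$, so Theorem~\ref{thm:filling} gives
\[
\|X\|<\frac{4\pi^2}{3v_4}\,\chi(X)\,.
\]
For closed hyperbolic $4$-manifolds the two sides are equal. In particular, the aspherical homology $4$-spheres of Ratcliffe and Tschantz \cite{RT}, whose simplicial volume is positive by \cite{FM2}, satisfy $\|X\|<8\pi^2/(3v_4)$.

\subsection{Quotients by Finite Groups}
Let $M$ be closed, and let $A$ be a finite group of orientation preserving isometries that does not act freely. Write $M/A=\widehat\Gamma\backslash\HH^n$. By \cite{Ar}, $\pi_1(M/A)$ is the quotient of $\widehat\Gamma$ by the normal subgroup generated by the elements that have a fixed point. This subgroup is infinite, because a lattice has no non-trivial finite normal subgroup. It therefore meets $\Gamma$ non-trivially, and Corollary~\ref{cor:maps} yields
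\[
\|M/A\|<\|M\|/|A|\,.
\]

\subsection{Exchanging Source and Target}
Let $M$ be closed. The collapsing map $M\#(S^1\times S^{n-1})\to M$ has degree one, and it preserves the simplicial volume by additivity under connected sums \cite{Gr}. It is not injective on fundamental groups. Thus in Theorem~\ref{thm:degree} one can drop the hypothesis of hyperbolicity on the target, but not on the source.

\end{document}
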